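\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\J}{\overline{J}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
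\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{A motivic support theorem for Hilbert schemes of planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Migliorini, Shende and Viviani expressed the $\ell$-adic cohomology of the Hilbert schemes of points on a reduced locally planar curve through the compactified Jacobians of its connected subcurves. We show that their formula is an isomorphism of relative Chow motives, over any perfect field. It holds with integer coefficients when the irreducible components are marked by sections, and with rational coefficients whatever their monodromy. Without the markings the integral statement is false. In particular the formula holds for the Chow groups and the integral cohomology of every reduced locally planar curve over an algebraically closed field.
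\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The symmetric powers of a nonsingular projective curve $C$ of genus $g$ are governed by its Jacobian. In cohomology this is Macdonald's formula \cite{Mac}
\begin{equation}\label{eq:mac}
\bigoplus_{n\ge 0}q^n H^*(C^{[n]})\cong\frac{\bigoplus_{i=0}^{2g}q^iH^i(J_C)[-i]}{(1-q)(1-q\LL)},
\end{equation}
where $\LL=[-2](-1)$. The formula has a geometric origin, and so is not confined to rational cohomology. For pointed curves, Moonen and Polishchuk \cite{MP} proved its counterpart for integral Chow groups.

When $C$ is integral with planar singularities, \eqref{eq:mac} survives with Hilbert schemes on the left and the perverse filtration of the compactified Jacobian on the right. This is due to Maulik and Yun \cite{MY} and to Migliorini and Shende \cite{MS}. Rennemo \cite{Ren} gave another proof using Hecke correspondences. Maulik, Shen and Yin \cite{MSY,MSY2} lifted the perverse decomposition of the Jacobian to rational Chow motives, by a Fourier transform which is also available for reducible curves.

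The Hilbert schemes of a reducible curve contain more than its Jacobian.

\begin{example}
Two lines meeting in a point have genus zero, so the right side of \eqref{eq:mac} predicts a one-dimensional $H^2(C)$. There is a second class, the difference of the two lines. In the smoothing $u_1u_2=t$ it spans a summand of the direct image supported at $t=0$.
\end{example}

Migliorini, Shende and Viviani \cite{MSV} showed that in a versal family there is one such contribution for each decomposition of the curve into connected subcurves, and that the total is an exponential of the right side of \eqref{eq:mac}. Their proof combines the decomposition theorem with point counts on nodal curves, and gives an isomorphism of complexes of $\overline{\QQ}_\ell$-sheaves. Since then, Kivinen \cite{Kiv} has extended Rennemo's operators to the homology of reducible curves. Zhao \cite{Zhao} has extended the sheaf-theoretic formula across the nonreduced curves on $\PP^2$ and $\PP^1\times\PP^1$, using stable pairs. These results concern (co)homology with coefficients in a field of characteristic zero. They do not show that the formula is induced by algebraic cycles, and say nothing about torsion or Chow groups.

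Our goal is to prove the formula of \cite{MSV} for Chow motives with integer coefficients. We work over a perfect field $k$ of any characteristic. Curves are projective, geometrically reduced and locally planar.

\begin{definition}
A family of curves $\pi:\cC\to B$ is \emph{H-smooth} \cite{MSV} if all the relative Hilbert schemes $\cC^{[n]}$, $n\ge0$, are smooth over $k$. It is \emph{split} if it is given finitely many sections $p_1,p_2,\dots$ of its smooth locus which together meet every irreducible component of every geometric fibre.
\end{definition}

Versal families are H-smooth, and every family is split \'etale locally on the base. We use coefficients in a ring $\Lambda$, in either of two settings:
\begin{itemize}
\item[(Z)] $\Lambda=\ZZ$, and the family is split;
\item[(Q)] $\Lambda=\QQ$, with no condition on sections or monodromy.
\end{itemize}

Let $\iota_r:B_r\to B$ be the finite morphism parameterizing ordered decompositions $C=C_1\cup\dots\cup C_r$ of the fibres into connected subcurves without common components. It carries families $\cC_1,\dots,\cC_r$ and the locally constant function $\delta=\sum_{i<j}C_i\cdot C_j$.

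Each decomposition should be counted once. In case (Z) we keep in $B_r$ only the ordering in which the sections first meet the subcurves, and we put $G_r=1$. In case (Q) we keep all orderings and put $G_r=\fS_r$. For $\sigma\in G_r$ let $\epsilon_\sigma=\prod(-1)^{C_i\cdot C_j}$, the product being over the pairs whose order is reversed by $\sigma$. We write $(\ )^\epsilon$ for the image of the projector $|G_r|^{-1}\sum_\sigma\epsilon_\sigma\sigma^*$.

Let $\CHM(B)$ be the category of relative Chow motives with coefficients in $\Lambda$. We write $h(X)$ for the motive of $X\to B$ and $\LL$ for the Lefschetz motive.

\begin{theorem}\label{thm:main}
In either setting, one can attach to every H-smooth family $\cC\to B$ of connected curves of arithmetic genus $g$ motives $h_0(\cC),\dots,h_{2g}(\cC)$ in $\CHM(B)$ with the following properties.
\begin{enumerate}[(a)]
\item For any relative fine compactified Jacobian $\J$ of the family, $h(\J)\cong\bigoplus_i h_i(\cC)$.
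\item The families $\cC_j\to B_r$ are H-smooth, and there is an isomorphism in $\CHM(B)[[q]]$
\begin{equation}\label{eq:main}
\bigoplus_{n\ge0}q^n\,h(\cC^{[n]})\;\cong\;\bigoplus_{r\ge1}\left(\iota_{r*}\Big((q\LL)^{\delta}\bigotimes_{j=1}^r\frac{\bigoplus_i q^i\,h_i(\cC_j)}{(1-q)(1-q\LL)}\Big)\right)^{\epsilon}.
\end{equation}
\end{enumerate}
\end{theorem}

Since $1-g+\delta=\sum_j(1-g(C_j))$, multiplication by $(q\LL)^{1-g}$ turns the right side into the exponential of \cite{MSV}. The isomorphisms are not canonical, and nonreduced curves are not treated here.

\begin{corollary}\label{cor:CH}
For $k=\CC$, the rational Betti realization of $h_i(\cC)$ is $IC(\bigwedge^iR^1\pi_{sm*}\QQ)[-i]$, where $\pi_{sm}$ is the subfamily of nonsingular curves. The decomposition of $R\pi^{[n]}_*\QQ$ into shifted perverse sheaves lifts to $h(\cC^{[n]})$, as predicted by Corti and Hanamura \cite{CH}.
\end{corollary}

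H-smoothness is needed to place the Hilbert schemes in $\CHM(B)$. In categories which allow singular total spaces it can be dropped.

\begin{corollary}\label{cor:any}
Let $\cC\to B$ be any family of connected curves, and read $h(X)$ as the direct image of the unit object. Then \eqref{eq:main} holds in the category of Beilinson motives over $B$, for objects $h_i$ whose sums are, \'etale locally, direct images from fine compactified Jacobians. If the family is split, the same is true in $D^b_c(B,\ZZ_\ell)$ for $\ell$ invertible in $k$, and in $D^b_c(B,\ZZ)$ for $k=\CC$.
\end{corollary}

\begin{corollary}\label{cor:local}
Let $C$ be a connected curve over an algebraically closed field. For each unordered decomposition $\lambda$ of $C$ into $r(\lambda)$ connected subcurves, let $\J_\lambda$ be the product of fine compactified Jacobians of these subcurves, for any general polarizations. The integral Chow groups of $\J_\lambda$ carry an additional grading such that
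\[
\bigoplus_{n\ge0}q^n\CH_*(C^{[n]})\cong\bigoplus_\lambda\frac{(q\LL)^{\delta(\lambda)}\bigoplus_iq^i\CH_*(\J_\lambda)_i}{\big((1-q)(1-q\LL)\big)^{r(\lambda)}},
\]
where $\LL$ raises dimension by one. The same formula holds for $H^*(-,\ZZ_\ell)$ and, over $\CC$, for $H^*(-,\ZZ)$.
\end{corollary}

One might hope for integer coefficients with no marking at all. This is false, even for a family of complex plane cubics with a section; see Example \ref{ex:sharp}.

We sketch the proof. For integral curves we use Rennemo's operators together with the divided powers of \cite{MP} (\S\ref{sec:integral}). The main work is to cross the reducible locus without the decomposition theorem. As in the theory of higher discriminants \cite{MS2}, we test the family with a function $w$ on the base vanishing on a stratum of reducible curves. For a suitable $w$, given by a residue, there are no critical points on the compactified Jacobian. On the Hilbert scheme, $w$ is a Morse--Bott function, and its critical locus is the Hilbert scheme of the disjoint union of the components (\S\ref{sec:reducible}).

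A computation on quadric bundles shows that the intersection pairing of cycles lying over the stratum factors through the motive of this critical locus. A triangularity argument, in the manner of stable envelopes \cite{MO}, splits that motive off. On the complement the pairing vanishes. This forces isomorphisms and projectors to extend across the stratum, and so takes the place of a support theorem (\S\ref{sec:support}).

\section{Background}

\subsection{Notation}\label{sec:notation}
Schemes are separated and of finite type over $k$, and smooth means smooth over $k$. A family of curves is flat and projective over a quasi-projective base. Connectedness and irreducibility of curves are meant geometrically. Chow groups have coefficients in $\Lambda$, and we use the refined Gysin maps of \cite{Ful} freely. Intersection complexes begin in degree zero.

For any family of curves, $\cC^{[n]}\to B$ is flat of relative dimension $n$, and the divisors supported in the smooth locus are dense in each fibre \cite{AIK,BGS}.

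A \emph{relative fine compactified Jacobian} $\J$ of a family of connected curves is an open subscheme of the moduli space of simple, torsion-free, rank one sheaves of fixed Euler characteristic, which is proper and surjective over $B$. Its fibres have pure dimension $g$, and line bundles are dense in them \cite[\S2]{MRV}. Split families have such Jacobians \cite[Theorems A and B]{Est}. The Jacobian defined by a general polarization on one fibre extends to a projective one over an \'etale neighbourhood \cite[\S2]{MSV}. For a disjoint union of families, $\J$ means the fibre product of their Jacobians.

\subsection{Relative Chow motives}\label{sec:motives}
The category $\CHM(B)$ of \cite{CH} is the pseudo-abelian category generated by objects $h(X)\otimes\LL^a$, where $X$ is a smooth scheme and $X\to B$ is proper, with
\[
\Hom(h(X)\otimes\LL^a,h(X')\otimes\LL^{a'})=\CH_{\dim X'-a+a'}(X\times_BX').
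\]
We write $\gamma^t$ for the transpose of a correspondence. For arbitrary $B$-schemes $T$ and $T'$, a class $\gamma\in\CH(X\times_BT')$ defines
\begin{equation}\label{eq:action}
\gamma_*:\CH(T\times_BX)\to\CH(T\times_BT'),\qquad z\mapsto \mathrm{pr}_*\Delta_X^!(z\times\gamma).
\end{equation}
Composition of correspondences is a special case. These maps are associative, and commute with proper push-forward and flat pull-back in $T$. Taking $T=\Spec K$, for any point of $B$ with values in an extension field $K$ of $k$, gives the action of a morphism \emph{on the fibres}. We call a morphism \emph{null} if it acts by zero on all fibres.

Motives can be pushed forward along proper maps of bases and pulled back along smooth ones. They can also be pulled back along any map $B'\to B$ of smooth schemes, provided the $X$ involved are flat over $B$ and $X\times_BB'$ is smooth. Pull-back does not change the action on fibres. Pulling back exterior products along the diagonal of $B$ defines the tensor product of summands of $h(X_1),\dots,h(X_r)$ whenever the $X_j$ are flat over $B$ and their fibre product is smooth. All our tensor products are of this kind.

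The next lemma is a form of Rost's nilpotence argument; compare \cite{VZ}.

\begin{lemma}\label{lem:fibres}
A null endomorphism is nilpotent. A morphism which is surjective on all fibres has a right inverse. A morphism which is bijective on all fibres is an isomorphism.
\end{lemma}

\begin{proof}
Let $T_0\subset T$ be an integral closed subscheme with function field $K$. A class on $X_{T_0}$ which vanishes on $X_K$ is supported over a proper closed subset of $T_0$. Hence a null endomorphism lowers the dimension of supports in $T$, and its $(\dim T+1)$-st power kills $\CH(X_T)$. Take $T=X$ and apply this to the diagonal.

By the same remark and noetherian induction, a morphism which is surjective on fibres is surjective over every $T$. If its target is $(X',e)$, a preimage of $e$ over $T=X'$ gives a right inverse. If the morphism is also injective on fibres, the identity of its kernel is null, hence zero.
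\end{proof}

By a \emph{cover} we mean a smooth surjection $B'\to B$ which, if $\Lambda=\ZZ$, is a disjoint union of open subsets of vector bundles on $B$. A $K$-point of $B$ lifts to $B'$ over a field $K'$ which is purely transcendental over $K$ if $\Lambda=\ZZ$, and finite over $K$ if $\Lambda=\QQ$. The map $\CH(X_K)\to\CH(X_{K'})$ is bijective in the first case, and is split by the normalized trace in the second. So a morphism which is null, surjective or bijective on fibres after passing to a cover has the same property over $B$. Likewise, for $\Lambda=\QQ$ it suffices to consider algebraically closed $K$.

\subsection{Clean motives}
The following condition replaces the absence of summands supported on a closed subset $\Sigma\subset B$.

\begin{definition}
A motive $M=(X,e)$ is \emph{clean along $\Sigma$} if, for every $B$-scheme $T'$ with image in $\Sigma$, every $\gamma\in\CH(X\times_BT')$ and every $K$-point of $B$, the map $\gamma_*:\CH(X_K)\to\CH(T'_K)$ vanishes on the image of $e$.
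\end{definition}

By associativity this depends only on the isomorphism class of $M$. It passes to sums, summands and twists, and can be checked on a cover. It is preserved by \'etale base change $B'\to B$, because $T'\times_{B'}\Spec K$ is then open in $T'\times_B\Spec K$.

\begin{lemma}\label{lem:clean}
\begin{enumerate}[(i)]
\item If $\iota:B'\to B$ is finite and $M\in\CHM(B')$ is clean along $\iota^{-1}\Sigma$, then $\iota_*M$ is clean along $\Sigma$.
\item Let $M$ and $M'$ be clean along $\Sigma$. Every summand of $M|_{B\setminus\Sigma}$ extends to a summand of $M$. Every isomorphism $M|_{B\setminus\Sigma}\cong M'|_{B\setminus\Sigma}$ extends to an isomorphism $M\cong M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Up to nilpotents, a fibre of $X\to B$ is a disjoint union of fibres of $X\to B'$. Regard $\gamma$ as a class on $X\times_{B'}(T'\times_BB')$. On each of these fibres, its action relative to $B$ is its action relative to $B'$ followed by a push-forward.

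(ii) By the localization sequence, restriction to $B\setminus\Sigma$ is surjective on morphisms, and its kernel consists of classes supported over $\Sigma$. A morphism out of $M$ or $M'$ with such a support is null. So restriction has nil kernel on both endomorphism rings, and idempotents and isomorphisms lift.
\end{proof}

\subsection{Deformation theory of locally planar curves}\label{sec:defo}
The results of this subsection go back to \cite{FGvS,Sh}; see also \cite[\S4]{MSV}. We recall the proofs, because we need the matrices to second order and in every characteristic.

Let $B$ be smooth and let $b$ be a geometric point, with values in $K$ and fibre $C$. We extend scalars to $K$. At each singular point of $C$, write the completed local ring of $\cC$ as $\widehat\cO_{B,b}[[u_1,u_2]]/(F)$. Let $R=K[[u_1,u_2]]$, let $f\in R$ be the reduction of $F$, let $O=R/(f)$, and let $\fc\subset O$ be the conductor. We omit the singular point from the notation; a direct sum over all singular points is understood where needed. The local Kodaira--Spencer map is
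\[
\kappa:T_bB\to O,\qquad v\mapsto\partial_vF .
\]

A torsion-free $O$-module $M$ of rank one is the cokernel of a square matrix $A$ over $R$ with $\det A=f$. Fix any such presentation. We write $A'$ for the adjugate matrix, and $\tau(M)\subset O$ for the ideal generated by the images of all homomorphisms $M\to O$.

\begin{lemma}\label{lem:matrix}
Let $S$ be a local Artin $K$-algebra, let $\wt f\in S[[u_1,u_2]]$ lift $f$, and put $\wt O=S[[u_1,u_2]]/(\wt f)$.
\begin{enumerate}[(i)]
\item The flat deformations of $M$ over $\wt O$ are the cokernels of the lifts $\wt A$ of $A$ with $\det\wt A=\wt f$.
\item The homomorphisms $\coker\wt A\to\wt O$ are the linear combinations of the rows of $\wt A'$. In particular they lift along with $\wt A$ to any extension of $S$.
\item The ideal $\tau(M)$ is generated by the entries of $A'$. It contains $\fc$ and the partial derivatives of $f$, and $\tau(\fc)=\fc$.
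\end{enumerate}
\end{lemma}

\begin{proof}
(i) Such a cokernel is flat and killed by $\wt f$. Conversely, a flat deformation is presented by a lift $\wt A$. It is a faithful $\wt O$-module, being free at the generic points. So $\det\wt A$ is $\wt f$ times an element reducing to $1$, and we rescale a column.

(ii) A homomorphism is a row $a$ with $a\wt A=\wt fc$ for some row $c$, that is, $a=c\wt A'$.

(iii) The first assertion follows from (ii), and $\partial f=\tr(A'\partial A)$. We may place $M$ between $O$ and its normalization. Then $\fc M\subset O$ and $1\in M$, so $\fc\subset\tau(M)$. Finally $\tau(\fc)$ is a module over the normalization, so it lies in $\fc$.
\end{proof}

\begin{proposition}\label{prop:tangent}
A family over a smooth base is H-smooth if and only if $T_bB\to O/\fc$ is surjective for all $b$. In that case every $\J$ is smooth over $k$ and flat over $B$. If $z$ is a point of $X=\cC^{[n]}$ or $X=\J$ over $b$, with ideal or sheaf $M$, then the image of $T_zX\to T_bB$ is $\kappa^{-1}(\tau(M))$.
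\end{proposition}

\begin{proof}
An infinitesimal deformation of $z$ lifts along a small extension as soon as the modules at the singular points lift. For $\cC^{[n]}$ this is Lemma \ref{lem:matrix}(ii), since a map of flat modules which is injective on the closed fibre is injective with flat cokernel. For $\J$ it holds because $H^2(\mathcal{H}om(M,M))=H^1(\mathcal{E}xt^1(M,M))=0$.

Let $\varpi$ span the kernel of the small extension. Lift the point of $B$ and the matrices arbitrarily, so that $\det\wt A-\wt f=\varpi a$ with $a\in R$. Changing the lifts by $\varpi v$ and $\varpi U$ changes $a$ by $\tr(A'U)-\partial_vF$. This gives the image of the tangent map. It also shows that $X$ is smooth if $\kappa$ is onto $O/\fc$. Flatness of $\J$ then follows from the dimension of its fibres.

Conversely, let $z$ be the subscheme defined by $\fc$. Then
\[
\dim T_z\cC^{[n]}-\dim B=\dim T_zC^{[n]}-\operatorname{rank}(T_bB\to O/\fc).
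\]
For a versal family the map is onto, by Lemma \ref{lem:matrix}(iii), and both sides equal $n$. So in any family the left side can equal $n$ only if the map is onto.
\end{proof}

\section{Integral curves}\label{sec:integral}

In this section $\cC\to B$ is an H-smooth family of integral curves of genus $g$.

\subsection{Operators}
Let $\cS\subset\cC$ be the locus where $\pi$ is smooth. Embed $\Gamma^\circ_{n,m}=\cS^{[n]}\times_B\cS^{[m]}$ in $\cC^{[n]}\times_B\cC^{[n+m]}$ by $(Z,Z')\mapsto(Z,Z+Z')$, and let $\Gamma_{n,m}$ be its closure. This cycle and its transpose define
\[
y_m:h(\cC^{[n]})\to h(\cC^{[n+m]}),\qquad\partial_m:h(\cC^{[n+m]})\to h(\cC^{[n]})\otimes\LL^m,
\]
with $y_0=\partial_0=1$. For a relative effective Cartier divisor $D$, multiplication of ideals gives $a_D:\cC^{[n]}\to\cC^{[n+\deg D]}$. For a section $p$ of $\cS$, the map $a_p$ is an isomorphism onto the relative Cartier divisor $\Delta_p=\{p\in Z\}$. We put $x_p=a_{p*}$ and $d_p=a_p^*$, and suppress Lefschetz twists when composing.

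\begin{lemma}\label{lem:weyl}
For $m\ge1$,
\begin{equation}\label{eq:weyl}
[x_p,y_m]=0,\qquad[d_p,y_m]=y_{m-1},\qquad[\partial_m,d_p]=0,\qquad[\partial_m,x_p]=\partial_{m-1}.
\end{equation}
On the Chow groups of a fibre over $K$, these relations hold for every smooth $K$-point $p$, and all the operators $x_p$ and $d_{p'}$ commute with one another.
\end{lemma}

\begin{proof}
The last two relations are the transposes of the first two. Each composite in the first two is obtained either by pushing $\Gamma$ forward along $a_p$, or by intersecting it with the preimage of $\Delta_p$ under one of the projections. On $\Gamma^\circ$ the relations are equalities of cycles, because the divisor $\{p\in Z\}$ is reduced and $\{p\in Z+Z'\}=\{p\in Z\}+\{p\in Z'\}$.

It remains to see that no component of these divisors lies in $\Gamma\setminus\Gamma^\circ$. At a geometric point of $\Gamma$, separate both subschemes into their parts at smooth and at singular points. The Hilbert schemes are \'etale locally the corresponding fibre products, and closure commutes with smooth base change. Hence $\Gamma_{n,m}$ is \'etale locally $\Gamma^\circ_{n_1,m_1}\times_B\Gamma_{n_2,m_2}$. Our divisors come from relative Cartier divisors on the first factor. They are therefore flat over the second factor, and their generic points lie in $\Gamma^\circ$.

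A smooth $K$-point of a fibre lies on a section after the smooth base change $\cS\to B$, so \eqref{eq:weyl} holds for it. The $x_p$ commute by functoriality, and so do the $d_p$. For $p\neq p'$ we have $a_{p}^{-1}\Delta_{p'}=\Delta_{p'}$, whence $d_{p'}x_p=x_pd_{p'}$. Finally $x_pd_p=c_1(\cO(\Delta_p))$ and $d_px_p=c_1(a_p^*\cO(\Delta_p))$, and over a field these line bundles are isomorphic.
\end{proof}

In case (Z), choose a section $p$ and put $x=x_p$, $d=d_p$. In case (Q), choose $H\in\operatorname{Pic}(\cC)_\QQ$ of relative degree one. Let $\mathrm{res}:\Gamma_{n,1}\to\cC$ be the residual point, and put $x=\mathrm{res}^*H\cap[\Gamma_{n,1}]$ and $d=x^t$.

The action of $x$ on a fibre depends only on the restriction of $H$ to that fibre. For $H=\cO(p)$ we recover $x_p$, since $\mathrm{res}^{-1}(p)$ is the graph of $a_p$ with multiplicity one. So on a geometric fibre
\[
x=\sum c_jx_{p_j},\qquad d=\sum c_jd_{p_j},\qquad\text{with }\sum c_j=1 .
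\]
In both cases, therefore, $x$ and $d$ commute and satisfy \eqref{eq:weyl} modulo null morphisms.

\subsection{The Macdonald formula}
We work modulo null morphisms; projectors and isomorphisms lift by Lemma \ref{lem:fibres}. Put
\[
\eta=\sum_{m\ge1}y_m(-d)^{m-1},\qquad\rho=\sum_{m\ge1}(-x)^{m-1}\partial_m .
\]
These sums are finite on each $h(\cC^{[n]})$. By \eqref{eq:weyl} the sums $d\eta$ and $\rho x$ telescope, and we get
\[
d\eta=1,\qquad\rho x=1,\qquad[x,\eta]=[d,\rho]=0 .
\]
Hence $\bigoplus_nh(\cC^{[n]})=\bigoplus_a\eta^a\ker d$. Both $x$ and $\rho$ act on $\ker d$, so $\ker d=\bigoplus_bx^bW$, where $W=\ker d\cap\ker\rho$ is the image of the projector $\Pi=(1-x\rho)(1-\eta d)$. Let $W_n$ be a summand of $h(\cC^{[n]})$ lifting the degree $n$ part of $W$.

\begin{theorem}\label{thm:integral}
Up to isomorphism $W_n$ is independent of the choices, and $W_n=0$ for $n>2g$. For every $n$, and every compactified Jacobian $\J$,
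\[
h(\cC^{[n]})\cong\bigoplus_{a+b+i=n}W_i\otimes\LL^b,\qquad h(\J)\cong\bigoplus_{i=0}^{2g}W_i .
\]
\end{theorem}

\begin{proof}
The first isomorphism is given by the maps $\eta^ax^b$. The other assertions can be checked on a fibre $C$ over a field $K$, algebraically closed in case (Q). Fix a smooth $K$-point $p$.

Let $\J^n$ be the compactified Jacobian containing the ideals of colength $n$. For $n\ge2g-1$, the Abel--Jacobi map $AJ:C^{[n]}\to\J^n_K$ is a $\PP^{n-g}$-bundle \cite[\S8]{AK}. For $n\ge2g$, the map $a_p$ embeds $C^{[n-1]}$ as a hyperplane subbundle, over the translation $t_p:\J_K^{n-1}\cong\J_K^n$. Filter $\CH(C^{[n]})$ by
\[
F_a=\sum_{b\le a}\zeta^bAJ^*\CH(\J^n_K),\qquad0\le a\le n-g,
\]
where $\zeta$ is a relative hyperplane class. Each $\gr_a$ is $\CH(\J^n_K)$, independently of $\zeta$. The operator $x_p$ induces the isomorphism $t_{p*}:\gr_a\to\gr_{a+1}$, and $d_p$ induces $t_p^*:\gr_a\to\gr_a$ for $a<n-g$. So $\ker d_p$ maps isomorphically to $\gr_{n-g}$ for $n\ge2g$, and $x_p$ is surjective on $\ker d_p$ in degrees $n>2g$. Thus the projector $\Pi_p$ built from $x_p$ and $d_p$ vanishes in these degrees.

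The operators $\nu=x-x_p$ and $\mu=d-d_p$ commute with $x_p$, $d_p$, $y_m$ and $\partial_m$. They therefore preserve the image of $\Pi_p$, and they shift its degree by $\pm1$. This image generates everything under $x_p$ and the corresponding $\eta$, so $\nu^{2g+1}=\mu^{2g+1}=0$. In the ring of operators commuting with $\mu$ and $\nu$, the projectors $\Pi$ and $\Pi_p$ are congruent modulo the nilpotent ideal $(\mu,\nu)$. Hence $W_n=0$ for $n>2g$. In the same way, the projectors for any two choices are congruent modulo a nilpotent ideal, so each maps the image of the other isomorphically onto its own.

Since the fibres of $\J^n$ are irreducible \cite{AIK}, twisting by a line bundle identifies $\J$ with $\J^n$ for some $n>2g$. Translations commute and $\nu$ is nilpotent, so $x$ also induces isomorphisms $\gr_a\to\gr_{a+1}$. Therefore $\CH(C^{[n]})=F_0\oplus x\CH(C^{[n-1]})$. The image of $x$ is the sum of the terms $\eta^ax^bW_i$ with $b>0$. So $AJ^*$, followed by projection to the terms with $b=0$, is bijective on fibres.
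\end{proof}

\begin{lemma}\label{lem:divisor}
For every relative effective Cartier divisor $D$, the morphism $a_D^*:h(\cC^{[n+\deg D]})\to h(\cC^{[n]})$ has a right inverse.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fibres} we may pass to a cover. So we may assume that there is a section $p$, and that for some large $m$ the bundle $\cO(mp-D)$ has a section which on no fibre is proportional to the canonical section of $\cO(mp)$. As the fibres are integral, these two sections span a pencil of relative Cartier divisors joining $mp$ to a divisor $D+D'$. The graphs of $a_{mp}$ and $a_{D+D'}$ are then rationally equivalent, so $a_D^*a_{D'}^*=d_p^m$. The right side is surjective on fibres.
\end{proof}

\section{Reducible curves}\label{sec:reducible}

In this section $\cC\to B$ is H-smooth, and its fibres have $c$ connected components.

\subsection{Families of subcurves}
The scheme $B_r$ is defined as an open subscheme of the $r$-fold fibre power of the relative Hilbert scheme of $\cC\to B$. Given a decomposition, write locally $f=f_1\cdots f_r$, where $f_j$ is an equation of $C_j$ and may be a unit. The ideal $\fa_j=(f/f_j)\subset O$ consists of the functions supported on $C_j$, and is an invertible module on $C_j$. Put $\fa=\bigoplus\fa_j$.

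We also use the filtration of $O$ by the ideals $\fb_j=(f_{j+1}\cdots f_r)$. The quotient $\fb_j/\fb_{j-1}$ is invertible on $C_j$, and the image of $\fa_j$ in it defines the Cartier divisor
\[
D_j=C_j\cap(C_1\cup\dots\cup C_{j-1}).
\]
In particular $O/\fa$ has length $\delta$.

\begin{lemma}\label{lem:Br}
The morphism $\iota_r$ is finite and unramified, $B_r$ is smooth of dimension $\dim B-\delta$ with tangent space $\kappa^{-1}(\fa)$, and the family $\coprod_j\cC_j\to B_r$ is H-smooth.
\end{lemma}

\begin{proof}
The degree, $h^0(\cO)$ and $h^1(\cO)$ of a subcurve are bounded, so $B_r$ is of finite type. Over a discrete valuation ring, a family of curves is locally a hypersurface in a regular, hence factorial, scheme. So the closures of the members of a generic decomposition are cut out by the factors of a local factorization of the equation. They form a decomposition of the reduced special fibre into connected subcurves. Thus $\iota_r$ is proper, and its fibres are finite.

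An infinitesimal deformation of a decomposition is a factorization $\wt f=\prod\wt f_j$ at each singular point, up to units. Along a small extension, changing $\wt f_j$ by $\varpi a_j$ changes the product by $\varpi\sum a_jf/f_j$. This sum runs through $\fa$, and determines each $a_j$ modulo $f_j$. Hence $\iota_r$ is unramified, with tangent space $\kappa^{-1}(\fa)$ and obstructions in $O/\fa$.

The conductor is the largest ideal of $O$ which is a module over the normalization. So $\fc=\bigoplus\fa_j\fc_j\subset\fa$, where $\fc_j$ is the conductor of $C_j$. By Proposition \ref{prop:tangent}, $\kappa$ is onto $O/\fa$, which gives smoothness and the dimension. Moreover $\kappa^{-1}(\fa)$ maps onto $\fa/\fc\cong\bigoplus\cO_{C_j}/\fc_j$, and this is the Kodaira--Spencer map of $\coprod\cC_j$.
\end{proof}

Let $B^{\le r}$ be the locus of curves with at most $r$ irreducible components. For $r\ge c$ it is the complement of the image of $\iota_{r+1}$, so it is open. Put $\Sigma_r=B^{\le r}\setminus B^{\le r-1}$.

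For the rest of this section we assume $B=B^{\le r}$ with $r>c$. Then $B_r/G_r\to B$ is finite, unramified and injective on geometric points. It makes $\Sigma_r$ a smooth closed subscheme. Fix $n$ and put
\[
Y=\coprod_{|\bn|=n-\delta}Y_\bn,\qquad Y_\bn=\cC_1^{[n_1]}\times_{B_r}\dots\times_{B_r}\cC_r^{[n_r]} .
\]
The map $(I_j)\mapsto I=\bigoplus\fa_jI_j$ is a proper monomorphism $Y\to\cC^{[n]}\times_BB_r$, since $\fa_jI_j=I\cap\fa_j$. So $\overline Y=Y/G_r$ is a smooth closed subscheme of $\cC^{[n]}$, of codimension $2\delta$. Its geometric points are the ideals which are direct sums of sheaves on the $r$ components. Let $N$ be its normal bundle.

\subsection{A Morse--Bott function}
The first step of the next proof rests on the duality between $\tau(M)$ and the endomorphism ring of $M$. This duality is due to Warmt, and is used in \cite[\S4]{MSV}.

\begin{proposition}\label{prop:morse}
Let $X$ be $\cC^{[n]}$ or $\J$. After replacing $B$ by a cover which is an open subset of a vector bundle, there is a function $w$ on $B$, vanishing on $\Sigma_r$, with the following property.
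\begin{enumerate}[(i)]
\item If $X=\J$, then $w$ has no critical point on $\{w=0\}\subset X$.
\item If $X=\cC^{[n]}$, then the critical points of $w$ on $\{w=0\}\subset X$ are the points of $\overline Y$, and the quadratic part of $w$ is a nondegenerate form on $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a conormal vector.} Let $b$ be a geometric point of $\Sigma_r$. Choose distinct $t_1,\dots,t_r\in K$, and let $t$ be the rational function on $C$ equal to $t_j$ on $C_j$. Choose a generator $\omega$ of the dualizing module at each singular point, and define
\[
\xi:O\to K,\qquad\xi(a)=\sum\operatorname{Res}(t\,a\,\omega),
\]
summing over all branches at all singular points. By Rosenlicht's description of the dualizing module,
\begin{equation}\label{eq:ros}
\xi\text{ vanishes on an ideal }\mathfrak j\subset O\quad\Longleftrightarrow\quad t\,\mathfrak j\subset O .
\end{equation}
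In particular $\xi(\fa)=0$, so $\xi\kappa$ is conormal to $\Sigma_r$.

Let $w$ be a function vanishing on $\Sigma_r$ with $dw_b=\xi\kappa$. By Proposition \ref{prop:tangent}, a point of $X$ over $b$ with sheaf $M$ is critical exactly when $\xi(\tau(M))=0$, that is, when $t\,\tau(M)\subset O$. As $M$ is reflexive, this says that $t$ is an endomorphism of $M$. Equivalently, $M$ is a direct sum of sheaves on the $C_j$. This never happens on $\J$, since $r>c$. On $\cC^{[n]}$ it happens exactly along $\overline Y$.

At every point of $\overline Y$ we have $\tau(I)\subset\fa$. So every function vanishing on $\Sigma_r$ vanishes to order two along $\overline Y$, and defines a quadratic form on $N$.

\emph{Step 2: the quadratic form.} Let $z\in\overline Y$ lie over $b$. Present its ideal by a block diagonal matrix $A=\operatorname{diag}(A_j)$ with $\det A_j=f_j$. For $i\neq j$, let $\Mat$ be the module of blocks in position $(i,j)$. Choose a subspace $E_{ij}\subset\Mat$ mapping isomorphically onto
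\[
\Mat/(A_i\Mat+\Mat A_j)=\coker A_i\otimes_R\coker A_j^t .
\]
The higher Tor groups vanish, since $f_i$ is a nonzerodivisor on $\coker A_j^t$. So $\dim E_{ij}=C_i\cdot C_j$, and $E=\bigoplus_{i\neq j}E_{ij}$ has dimension $2\delta$. For $U\in E$ we have, modulo cubic terms,
\[
\det(A+U)=f+f^{(2)}(U),\qquad f^{(2)}(U)=-\sum_{i<j}\frac f{f_if_j}\tr(A_i'U_{ij}A_j'U_{ji}).
\]

Choose $v\in T_bB\otimes\operatorname{Sym}^2E^\vee$ with $\kappa(v)\equiv f^{(2)}$ modulo $\fc$. Since $\fc\subset\tau(I)$, we can add quadratic terms to $A+U$ so that its determinant becomes $f+\partial_vF$. Lemma \ref{lem:matrix} now gives a map from the second order neighbourhood of $0\in E$ to $X$, centred at $z$, along which $w$ pulls back to $\xi\kappa(v)=\xi(f^{(2)})$. We claim that this form on $E$ is nondegenerate. It then follows that the induced linear map $E\to N_z$ is an isometry onto $N_z$, which is therefore nondegenerate.

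The pairing between the blocks $(i,j)$ and $(j,i)$ descends to the quotients above, because $\xi(\fa)=0$. Suppose that $U\in\Mat$ pairs to zero with every opposite block, and let $a$ be an entry of $A_i'UA_j'$. By \eqref{eq:ros}, the function $(t-t_j)\,af/(f_if_j)$ lies in $O$. It is supported on $C_i$, so it lies in $\fa_i$. As $t_i\neq t_j$, this gives $a\in(f_i,f_j)$.

Write $A_i'UA_j'=f_iP_1+f_jP_2$. Then $f_iP_1=(A_i'U-P_2A_j)A_j'$. The module $\Mat/\Mat A_j'$ has projective dimension at most one and is killed by $f_j$, so $f_i$ is a nonzerodivisor on it. Hence $P_1=V_1A_j'$ for some $V_1$. Symmetrically $P_2=A_i'V_2$. Cancelling $A_i'$ and $A_j'$ gives $U=A_iV_1+V_2A_j$, which proves the claim.

\emph{Step 3: a global function.} Choose a vector bundle on $B$ surjecting onto the ideal of $\Sigma_r$. Its total space carries a tautological function $w$, which vanishes over $\Sigma_r$. At the points over $b\in\Sigma_r$, the differential $dw$ runs through the pull-backs of all conormal vectors at $b$. Pull $X$ back to this total space.

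Near a point of $\overline Y$ where the form is nondegenerate, the critical locus of $w$ is $\overline Y$. So the remaining critical points on $\{w=0\}$ form a closed set; for $X=\J$ we take all critical points on $\{w=0\}$. Remove the image of this set, which is closed by properness. What is left maps onto $\Sigma_r$ by Steps 1 and 2. It maps onto $B\setminus\Sigma_r$ because it contains $\{w\neq0\}$.
\end{proof}

\subsection{Attracting loci}\label{sec:attr}
Let $X=\cC^{[n]}$ and let $w$ be as in Proposition \ref{prop:morse}. On $X\times_BB_r$, the lengths $\ell_j$ of $\cO_Z/\fb_j\cO_Z$ are upper semicontinuous. On $Y_\bn$ they take the values
\[
\ell_j(\bn)=\sum_{i>j}(n_i+\deg D_i),
\]
and these values determine $\bn$. Let $X_\bn^+\supset Y_\bn$ be the locally closed subscheme of $X\times_BB_r$ over which all the $\cO_Z/\fb_j\cO_Z$ are flat of length $\ell_j(\bn)$. The graded pieces of the ideal of $Z$, as subsheaves of the line bundles $\fb_j/\fb_{j-1}$, define a morphism to a fibre product over $B_r$,
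\begin{equation}\label{eq:gr}
\gr:X_\bn^+\to\prod_j\cC_j^{[n_j+\deg D_j]},\qquad\text{with}\quad\gr|_{Y_\bn}=\prod_ja_{D_j} .
\end{equation}

\begin{lemma}\label{lem:attr}
The scheme $X_\bn^+$ is smooth along $Y_\bn$. The normal bundle $N^+$ of $Y_\bn$ in it is an isotropic subbundle of $N$ of rank $\delta$. The subbundles given by two orderings meet in codimension $\sum C_i\cdot C_j$, summed over the pairs on which the orderings disagree.
\end{lemma}

\begin{proof}
We claim that an Artin point of $X\times_BB_r$, centred on $Y_\bn$, lies in $X^+_\bn$ exactly when its ideal $\wt I$ is locally presented by a block upper triangular matrix whose diagonal blocks have determinants $\wt f_j$. If the point lies in $X_\bn^+$, the graded pieces of the filtration $\wt I\cap\fb_j$ are flat, and we assemble their presentations by the horseshoe lemma. Conversely, given such a matrix, the first $j$ blocks present the submodule killed by $\wt f_1\cdots\wt f_j$, which is $\wt I\cap\fb_j$. So $\wt I/(\wt I\cap\fb_j)\to\wt O/\fb_j$ is a map of flat modules, injective on the closed fibre, and its cokernel is flat.

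Since $\coprod\cC_j$ is H-smooth, the proof of Proposition \ref{prop:tangent} lifts the point of $B_r$ together with the diagonal blocks along any small extension. Lift the other blocks arbitrarily, and lift the inclusion in $\wt O$ by Lemma \ref{lem:matrix}(ii). This proves smoothness.

As $w$ vanishes on $X_\bn^+$, the bundle $N^+$ is isotropic, so its rank is at most $\delta$. Under the isomorphism $E\cong N_z$, its fibre contains $\bigoplus_{i<j}E_{ij}$, which has dimension $\delta$. So the two are equal, and the last assertion follows.
\end{proof}

\section{Support theorems}\label{sec:support}

\subsection{Crossing one stratum}

\begin{theorem}\label{thm:stratum}
Let $\cC\to B$ be H-smooth, with $B=B^{\le r}$ and $r>c$.
\begin{enumerate}[(i)]
\item For every $\J$, the motive $h(\J)$ is clean along $\Sigma_r$.
\item There is a decomposition $h(\cC^{[n]})\cong(h(Y)\otimes\LL^\delta)^\epsilon\oplus M$ in which $M$ is clean along $\Sigma_r$.
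\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be $\J$ or $\cC^{[n]}$. In the first case put $Y=\emptyset$. Write $P=(h(Y)\otimes\LL^\delta)^\epsilon$. We must find $a:P\to h(X)$ and $b:h(X)\to P$ such that $ba=1$ and $(X,1-ab)$ is clean along $\Sigma_r$.

\emph{Step 1: passing to a cover.} It suffices to do this over the cover of Proposition \ref{prop:morse}. Indeed, pull-back to an open subset of a vector bundle is surjective on Chow groups, so $a$ and $b$ come from morphisms over $B$. There $ba-1$ is null, and we replace $b$ by $(ba)^{-1}b$, which has the same pull-back. Cleanness can be checked on the cover. So we assume that $w$ exists on $B$.

\emph{Step 2: factoring the intersection pairing.} Let $D=\{w=0\}\subset X$. Let $\phi:\wt D\to X$ be its strict transform in the blow-up of $\overline Y$. Apply Proposition \ref{prop:quadric} to the covering $Y\to\overline Y$ and the subbundle $N^+$. We obtain a morphism $s:h(\wt D)\otimes\LL\to h(Y)\otimes\LL^\delta$ with
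\[
\phi^*\phi_*=s's,\qquad s'=(-1)^\delta|G_r|^{-1}s^t .
\]
When $Y$ is empty this just says that $\phi^*\phi_*=c_1(\cO(D))=0$. By Lemma \ref{lem:attr} and Proposition \ref{prop:quadric}(iii), $s$ takes values in $P$.

We show in Step 3 that $s:h(\wt D)\otimes\LL\to P$ has a right inverse $\alpha$. The projector defining $P$ is its own transpose, so $s':P\to h(\wt D)$ then has a left inverse $\beta$. Put $a=\phi_*\alpha$, $b=\beta\phi^*$ and $e=1-ab$. Then
\[
ba=\beta s's\alpha=1,\qquad\phi^*e\,\phi_*=s's-s's\alpha\beta s's=0 .
\]

If $T$ maps to $\Sigma_r$, then $X_T=D_T$, and $\phi_*:\CH(\wt D_T)\to\CH(X_T)$ is onto. For $\Lambda=\QQ$ this holds because $\wt D\to D$ is proper and surjective. For $\Lambda=\ZZ$ it holds because $Y=\overline Y$, so that every field-valued point of $D$ lifts to $\wt D$, through $\PP(N^+)$ if it lies on $Y$. Now let $\gamma\in\CH(X\times_BT')$ and $z\in\CH(X_K)$ both lie over $\Sigma_r$. Lift them to $\wt\gamma$ and $\wt z$ on $\wt D$. By the projection formula,
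\[
\gamma_*e\,z=\wt\gamma_*\,\phi^*e\,\phi_*\wt z=0 .
\]
Hence $(X,e)$ is clean along $\Sigma_r$.

\emph{Step 3: triangularity.} By Lemma \ref{lem:fibres}, the existence of a right inverse can be checked on a cover. So in case (Q) we may assume that the family is split. Then $P$ projects isomorphically to the summand given by the preferred ordering. In both cases we may therefore assume $B_r=\Sigma_r$ and $Y=\overline Y$. We treat the connected components of $\Sigma_r$ separately.

By Lemma \ref{lem:divisor}, the morphism $(\prod a_{D_j})^*$ has a right inverse $\gamma_\bn$. Shrink $X_\bn^+$ to a smooth neighbourhood of $Y_\bn$, of dimension $\dim Y_\bn+\delta$. Its blow-up $\wt X_\bn^+$ along $Y_\bn$ is locally closed in $\wt D$, and meets the exceptional divisor transversally in $\PP(N^+)$. Pull $\gamma_\bn$ back along \eqref{eq:gr} to a class on $Y_\bn\times_B\wt X_\bn^+$. The closure of a representing cycle in $Y_\bn\times_B\wt D$ is a morphism
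\[
\alpha_\bn:h(Y_\bn)\otimes\LL^\delta\to h(\wt D)\otimes\LL .
\]

The component of $s\alpha_\bn$ in $h(Y_{\bn'})\otimes\LL^\delta$ depends only on the restriction of $\alpha_\bn$ over a neighbourhood of $Y_{\bn'}$. By semicontinuity, it vanishes unless $\ell_j(\bn')\ge\ell_j(\bn)$ for all $j$. Near $Y_\bn$ the subscheme $X^+_\bn$ is closed. There, by \eqref{eq:gr} and the choice of $\gamma_\bn$, the intersection of $\alpha_\bn$ with the exceptional divisor is the graph of $\PP(N^+)\to Y_\bn$. By Proposition \ref{prop:quadric}(ii), the component for $\bn'=\bn$ is thus $(-1)^{\delta-1}$. So $s\circ\bigoplus\alpha_\bn$ is triangular with invertible diagonal, and $s$ has a right inverse.
\end{proof}

\subsection{The main theorem}
For an H-smooth family whose fibres have $c$ connected components, call $M\in\CHM(B)$ \emph{clean} if $M|_{B^{\le r}}$ is clean along $\Sigma_r$ for every $r>c$. By Lemma \ref{lem:clean}(ii) and induction on $r$, two clean motives which are isomorphic over $B^{\le c}$ are isomorphic. By Theorem \ref{thm:stratum}(i), every $h(\J)$ is clean.

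\begin{proof}[Proof of Theorem \ref{thm:main}]
Over $B^{\le1}$ we have the summand $W_i$ of $h(\cC^{[i]})$. Suppose that it has been extended to a clean summand over $B^{\le r-1}$. On that open set, $h(\cC^{[i]})$ agrees with the motive $M$ of Theorem \ref{thm:stratum}(ii). So the summand extends to a summand of $M$ over $B^{\le r}$, which is again clean. We define $h_i(\cC)$ to be the resulting clean extension of $W_i$ to $B$. It is unique up to isomorphism, and compatible with \'etale base change.

Both sides of (a) are clean, and they agree over $B^{\le1}$ by Theorem \ref{thm:integral}. This proves (a).

By Lemma \ref{lem:Br}, the families $\cC_j\to B_r$ are H-smooth and the tensor products in \eqref{eq:main} are defined. In case (Z) these families are split over each connected component of $B_r$. In case (Q) they are the pull-backs of a single family on $B_r/\fS_{r-1}$ along the $r$ \'etale projections. We make all choices on that quotient and pull them back. Then the tensor products, and the products of the isomorphisms of Theorem \ref{thm:integral}, are $\fS_r$-equivariant.

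Each $\bigotimes_jh_{i_j}(\cC_j)$ is clean for the family $\coprod\cC_j\to B_r$. Indeed, on a cover (trivial in case (Z), \'etale in case (Q)) every $\cC_j$ has a fine compactified Jacobian $\J_j$. By (a), the tensor product is then a summand of the clean motive $h(\prod\J_j)$.

Fix $n$, and let $R_r$ be the coefficient of $q^n$ in the $r$-th term of \eqref{eq:main}. For $m>r$, the $m$-th stratum of $B_r$ is $\iota_r^{-1}\Sigma_m$. So Lemma \ref{lem:clean}(i) shows that $R_r|_{B^{\le m}}$ is clean along $\Sigma_m$. For $m<r$ we have $R_r|_{B^{\le m}}=0$.

We prove (b) over $B^{\le m}$ by induction on $m$. The case $m=1$ is Theorem \ref{thm:integral}. Let $m>1$ and work over $B^{\le m}$. The families $\cC_j\to B_m$ now have integral fibres, so Theorem \ref{thm:integral} identifies $R_m$ with $(h(Y)\otimes\LL^\delta)^\epsilon$. Hence $h(\cC^{[n]})\cong R_m\oplus M$ by Theorem \ref{thm:stratum}(ii). The motives $M$ and $\bigoplus_{r<m}R_r$ are clean along $\Sigma_m$, and by induction they are isomorphic on its complement. By Lemma \ref{lem:clean}(ii) they are isomorphic.
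\end{proof}

\subsection{Realizations and arbitrary families}
For $f:X\to B$ and $f':X'\to B$, the morphisms between the direct images of the constant sheaves are the Borel--Moore classes on $X\times_BX'$, and the cycle class map defines a functor $h(X)\mapsto Rf_*\QQ$ \cite{CH}. The construction uses only base change and Poincar\'e duality on smooth schemes, so it applies to $\ZZ$ and $\ZZ_\ell$ as well. Jin \cite{Jin} constructed the analogous functor from rational Chow motives over $B$ to Beilinson motives. These functors respect finite direct images and our tensor products, because cycle classes commute with push-forward, exterior products and refined Gysin maps.

\begin{proof}[Proof of Corollary \ref{cor:CH}]
For an H-smooth family, no summand of the rational direct image from a fine compactified Jacobian has support of positive codimension \cite[\S1]{MSV}. By Theorem \ref{thm:main}(a), applied \'etale locally, the realization of $h_i(\cC)$ is therefore a sum of shifted intersection complexes with full support. Over the locus of nonsingular curves, comparing Theorem \ref{thm:integral} with Macdonald's formula identifies it, by induction on $i$, with $\bigwedge^iR^1\pi_{sm*}\QQ[-i]$.

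The exterior product of the realizations of the $h_{i_j}(\cC_j)$ is thus a shifted perverse sheaf on $(B_r)^r$. It is a summand of the direct image from the product of the $\cC_j^{[i_j]}$, to which the diagonal is transverse by Lemma \ref{lem:Br}. Its restriction to the diagonal is noncharacteristic, hence again a shifted perverse sheaf. Finally $\iota_{r*}$ is exact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:any}]
Embed $\cC$ in $\PP^m\times B$ so that $H^1(C,\cO(1))=0$ for every fibre. The connected curves in $\PP^m$ with this property and the given Hilbert polynomial form an open subset $\mathcal H$ of the Hilbert scheme. For such a curve, the cokernel of $\cO_C(1)^{m+1}\to N_{C/\PP^m}$ is the sheaf $T^1$ of first order deformations of the singularities. So $H^1(N_{C/\PP^m})=0$, and $H^0(N_{C/\PP^m})$ maps onto $H^0(T^1)$. Thus the universal family over $\mathcal H$ is H-smooth.

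In the split case, replace $\mathcal H$ by the smooth $\mathcal H$-scheme parameterizing tuples of smooth points whose sum is ample. Apply Theorem \ref{thm:main} to the universal family, realize, and pull back to $B$. The schemes $\cC^{[n]}$ and $B_r$ commute with base change, and so do proper direct images and tensor products.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Place $C$ in a split H-smooth family. The points of $\coprod_rB_r$ over $[C]$ are the decompositions $\lambda$. On an \'etale neighbourhood of each, the chosen Jacobians extend, and Theorem \ref{thm:main}(a) decomposes the motive of their product. Grade it by $i=\sum i_j$. For Chow groups, let the transposes of these projectors and of \eqref{eq:main} act on the fibres by \eqref{eq:action}. For cohomology, take stalks of the realizations.
\end{proof}

\begin{example}\label{ex:sharp}
The sections cannot be omitted in case (Z). For a smooth conic over $B=\Spec k$, an integral formula would make the unit motive a summand of $h(C)$. This would give a zero-cycle of degree one, which need not exist.

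One section does not suffice either. Consider the H-smooth family of all reduced complex plane cubics with a marked smooth point. For integral sheaves, read $(\ )^\epsilon$ as descent to $B_r/\fS_r$ twisted by $\epsilon$. Over the locus of triangles, $R^6\pi_*^{[3]}\ZZ$ is the permutation local system on the irreducible components of $C^{[3]}$. The term $r=3$ of \eqref{eq:main}, for which $\delta=3$, would give it a rank one direct summand on which a loop exchanging the two unmarked lines acts by $-1$. This is impossible: $H^1(\ZZ/2,-)$ vanishes on permutation modules, but not on the sign module.
\end{example}

\section{Appendix: quadratic singularities}

Let $X$ be a smooth scheme, proper over $B$, and let $\overline Y\subset X$ be a smooth closed subscheme of codimension $2\delta>0$. Let $w$ be a function on $X$ vanishing to order two along $\overline Y$, whose quadratic part is nondegenerate on the normal bundle $N$. Assume that $w$ has no other critical point on $D=\{w=0\}$. The strict transform $\phi:\wt D\to X$ of $D$ in the blow-up of $\overline Y$ is then smooth, and its exceptional divisor is the smooth quadric bundle $Q\subset\PP(N)$.

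Let $Y\to\overline Y$ be finite \'etale, of degree $m$ invertible in $\Lambda$, and let $N^+\subset N_Y$ be an isotropic subbundle of rank $\delta$. Writing $L$ for the tautological line subbundle, put
\[
\psi=2[\PP(N^+)]-c_{\delta-1}\big((N^+)^\vee-L\big)\in\CH^{\delta-1}(Q_Y).
\]
Classes of this kind were studied by Edidin and Graham \cite{EG}. Pushed forward to $\wt D\times_BY$, the class $\psi$ is a morphism $s:h(\wt D)\otimes\LL\to h(Y)\otimes\LL^\delta$.

\begin{proposition}\label{prop:quadric}
\begin{enumerate}[(i)]
\item We have $\phi^*\phi_*=(-1)^\delta m^{-1}s^ts$.
\item The class $\psi$ has degree $(-1)^{\delta-1}$ on the fibres of $\PP(N^+)\to Y$.
\item Replacing $N^+$ by another isotropic subbundle of rank $\delta$, which meets it in codimension $l$, multiplies $\psi$ by $(-1)^l$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma:\wt X\to X$ be the blow-up, with $j:\PP(N)\to\wt X$ and $p:\PP(N)\to\overline Y$. On $\PP(N)\times_{\overline Y}\PP(N)$ put $\Xi=c_{2\delta-2}(N-L_1-L_2)$. We first check the identity of correspondences
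\[
\sigma^*\sigma_*=1+j_*\,\Xi\,j^* .
\]
For any $B$-scheme $T$, the group $\CH(\wt X_T)$ is generated by classes $\sigma^*z$ and $j_*z$. Both sides fix $\sigma^*z$, since $\Xi p^*=0$ for degree reasons. By the excess intersection formula, the left side sends $j_*z$ to $j_*(c_{2\delta-1}(N-L)\,p^*p_*z)$. The right side sends it to $j_*(z+\Xi(c_1(L)z))$. These agree, because the relative diagonal has class $c_{2\delta-1}(N-L_1-L_2)$, and so
\[
c_{2\delta-1}(N-L_2)=[\Delta]+c_1(L_1)\,\Xi .
\]

The divisor $\wt D$ is transverse to $\PP(N)$ and has normal bundle $\cO(-2Q)$. Hence $\phi^*\phi_*$ is the push-forward of
\[
\theta=\Xi|_{Q\times_{\overline Y}Q}-2[\Delta_Q].
\]
For (i) it suffices to show that $\theta=(-1)^\delta\,\psi\times\psi$ after pull-back to $Y$.

Pull back further to the flag bundle of $N^+$, and to the affine bundles of splittings of the flag and of isotropic complements. This is injective on Chow groups, and makes $N$ the hyperbolic form on a sum of line bundles. So it is enough to prove the identity in the equivariant Chow ring of the square of a split quadric, for a torus acting on $N^+$ with weights $t_1,\dots,t_\delta$. This space is cellular, so we may check the identity at the fixed points \cite{EG2}.

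The fixed points of the quadric are indexed by the weight $u\in\{\pm t_i\}$ of $L$. Put $e=\prod t_i$. For a representation $V$ of rank $a$, the equality $(1-u)/(1+u)=2/(1+u)-1$ gives
\begin{equation}\label{eq:trick}
c_a(V+L^{-1}-L)=2c_a(V\otimes L^{-1})-c_a(V).
\end{equation}

Let $V$ have the weights $-t_j$, $j\neq i$. At $u=t_i$, the class $[\PP(N^+)]$ restricts to $c_{\delta-1}(V\otimes L^{-1})$, so $\psi$ restricts to $c_{\delta-1}(V)$ by \eqref{eq:trick}. At $u=-t_i$, the class $\psi$ restricts to $-c_{\delta-1}(V)$. In both cases
\[
\psi|_u=(-1)^{\delta-1}e/u .
\]
For $u\neq u'$, the restriction $\theta|_{(u,u')}$ is the product of the other weights of $N$, which is $(-1)^\delta e^2/(uu')$. For $u=u'$, let $V$ have the weights of $N$ other than $\pm u$. The tangent space to the quadric is $V\otimes L^{-1}$, so \eqref{eq:trick} gives $\theta|_{(u,u)}=-c_{2\delta-2}(V)=(-1)^\delta e^2/u^2$. This proves (i).

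The formula for $\psi|_u$ shows that $\psi$ restricts to $(-1)^{\delta-1}c_{\delta-1}(N^+/L)$ on $\PP(N^+)$, which gives (ii). Replacing $t_1$ by $-t_1$ shows that $\psi$ has the opposite degree on the linear spaces of the other ruling. Two maximal isotropic subspaces lie in the same ruling exactly when they meet in even codimension. If $\psi'$ is defined by a second subbundle, then $\psi'\times\psi'=\psi\times\psi$, since $\theta$ does not depend on $N^+$. Applying both sides to the projective bundle of the second subbundle gives (iii).
\end{proof}

\end{document}
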